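\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,left=3cm,right=2cm,top=2.5cm,bottom=2.5cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\g}{\mathbf{g}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}

\title{Merger of Brill--Lindquist black holes for the Einstein vacuum equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that two black holes of arbitrary masses, released from rest, can merge. For an open interval of separations, the Brill--Lindquist initial data have no common horizon, but their evolution contains a trapped sphere around both holes. As the mass ratio tends to zero, this holds up to arbitrarily large multiples of the gap at which a common horizon first appears in the data.
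\end{abstract}

\section{Introduction}

We show that two black holes which start at rest, inside two separate apparent horizons, can merge under the Einstein vacuum equations. The masses are arbitrary. The initial data are the explicit ones of Brill and Lindquist \cite{BL}, which are a standard starting point for simulations of head-on collisions.

Mergers in which one mass tends to zero were constructed by Hintz \cite{Hintz}. There the spacetime is built first, around a timelike geodesic, and the initial data are an output of the construction. That method does not apply to prescribed data or to comparable masses. To our knowledge, no Brill--Lindquist data were previously proved to merge. Other earlier work is discussed at the end of the introduction.

We begin with the equations and the definition of a merger. A vacuum initial data set $(\Sigma,g,k)$ has a maximal globally hyperbolic development $(\cM,\g)$, in which $\Sigma$ is a Cauchy surface with metric $g$ and second fundamental form $k$, and
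\[
\Ric(\g)=0 .
\]
The Brill--Lindquist data with masses $m_1,m_2>0$ and separation $d=|p_1-p_2|$ are
\begin{equation}\label{BL}
\Sigma=\R^3\setminus\{p_1,p_2\},\qquad g_d=\psi^4\,dx^2,\qquad k=0,\qquad
\psi=1+\frac{m_1}{2|x-p_1|}+\frac{m_2}{2|x-p_2|}.
\end{equation}
The end $|x|\to\infty$ has mass $m_1+m_2$. Each puncture $p_i$ is another asymptotically flat end, hidden behind one of the holes.

Let $S$ be a closed surface in a spacelike hypersurface, with outer unit normal $\nu$ and mean curvature $H=\operatorname{div}_S\nu$. Its null expansions are $\theta_\pm=\tr_S k\pm H$. It is \emph{trapped} if $\theta_+<0$ and $\theta_-<0$. The \emph{apparent horizon} of the hypersurface is the outermost surface with $\theta_+=0$.

\begin{defi}\label{defmerge}
Let $(g,k)$ be vacuum data on $\Sigma$. A closed, connected, embedded surface in a Cauchy surface of $\cM$ is \emph{common} if it is homologous in $\cM$ to a large sphere $\{|x|=R\}\subset\Sigma$. We say that the data \emph{merge} if
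\begin{enumerate}
\item $\Sigma$ contains no common surface with $\theta_+\le0$;
\item some smooth spacelike Cauchy surface in the causal future of $\Sigma$ contains a common trapped sphere.
\end{enumerate}
\end{defi}

A surface in $\Sigma$ is common precisely when it encloses both punctures. The first condition therefore says that the holes start inside different components of the apparent horizon. The second implies that every asymptotically flat Cauchy surface through the trapped sphere has a common apparent horizon (see Lemma \ref{AM}). This is the usual criterion for a merger in numerical relativity.

Let $d_*=d_*(m_1,m_2)$ be the supremum of the separations for which \eqref{BL} contains a common surface with $H\le0$. Our main result is the following.

\begin{thm}\label{main}
For all $m_1,m_2>0$ we have $0<d_*<\infty$, and there is $d^*>d_*$ such that the Brill--Lindquist data merge for every $d\in(d_*,d^*)$. These mergers are stable: if vacuum data $(g_n,k_n)$ converge to such a $(g_d,0)$ in the sense of Definition \ref{defconv}, then they merge for all large $n$.
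\end{thm}

The perturbations need not have any symmetry, and $k_n$ need not vanish.

For a small mass ratio we can estimate the range of separations. In the absence of the second hole, the horizon of the first is the sphere $|x-p_1|=m_1/2$. We therefore write
\[
\mu=\frac{m_2}{m_1},\qquad d=\frac{m_1}{2}\,e^{\ell},\qquad d_*=\frac{m_1}{2}\,e^{\ell_*},
\]
and call $\ell$ the \emph{gap}.

\begin{thm}\label{extreme}
There is an absolute constant $K_0$ such that $0\le\ell_*\le K_0\,\mu\log(1/\mu)$ for all small $\mu$. For every $K>0$ there is $\mu_0>0$ such that, if $\mu<\mu_0$, the Brill--Lindquist data merge whenever
\[
\ell_*<\ell\le K\,\mu\log(1/\mu).
\]
\end{thm}

Let us explain the proofs. For Theorem \ref{main} we first study the critical data $d=d_*$. By compactness they contain a common stable minimal surface. This surface cannot be totally geodesic, because it would then be a Euclidean sphere and $\psi$ would have only one pole. Its shear makes a suitable push into the future strictly trapped. Strict trapping survives a small increase of $d$, whereas the common surface in the initial slice disappears by the definition of $d_*$.

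A perturbation of a borderline configuration was used in this way by Castro, C\'ordoba, Fefferman, Gancedo and G\'omez-Serrano \cite{CCFGG} to produce splash singularities in a viscous fluid, and by Giga and Ito \cite{GI} for surface diffusion. Deforming a marginal surface by a principal eigenfunction is a classical technique; see \cite{AMS}, and also \cite{BOM} for trapped surfaces near time-symmetric slices.

Theorem \ref{extreme} needs more than Cauchy stability. The trapped sphere that we construct appears after a time of order $K\log(1/\mu)$, measured in units of the small mass. In the same units, the data near the small hole differ from Schwarzschild data by a fixed power of $\mu$. Energy estimates lose a factor $\mu^{-CK}$ over this time, which is too much for large $K$. We use the mode stability theorem of H\"afner, Hintz and Vasy \cite{HHV} to show that linear waves grow more slowly than any exponential. We then build an approximate solution of high order, following Grenier \cite{Gr}, and apply the energy estimate only to the remainder. The trapped sphere is an explicit graph with a logarithmic profile. The bound on $\ell_*$ comes from a maximum principle.

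Section \ref{secequations} rewrites the data on a cylinder, and Section \ref{seclemmas} collects the auxiliary lemmas. Theorem \ref{main} is proved in Section \ref{secstability}. Sections \ref{seclinear} and \ref{seciteration} treat the linear and nonlinear equations near the small hole. Section \ref{secsphere} completes the proof of Theorem \ref{extreme}. Two technical proofs are postponed to the appendices.

We point out what is not proved here. One expects the data \eqref{BL} to merge for every $d>d_*$, and this remains open. For comparable masses we have no explicit lower bound on $d^*-d_*$. We make no claim about the event horizon or the final state.

We end with some references. Brill and Lindquist \cite{BL} observed that a common minimal surface appears at small separations. For equal masses $m$, the numerical value is $d_*\approx1.53\,m$ \cite{Cadez}. Numerical evolutions of two holes released from rest go back to Hahn and Lindquist \cite{HL} and to Smarr, \v{C}ade\v{z}, DeWitt and Eppley \cite{SCDE}. Detailed computations of the horizons can be found in \cite{MAMSW,PBKS}.

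On the rigorous side, Chru\'sciel and Mazzeo \cite{CM} studied many-black-hole data with disconnected horizons. Andersson, Mars, Metzger and Simon \cite{AMMS} proved that a common horizon must form \emph{if} two marginally trapped surfaces come sufficiently close. Xie and Prasad \cite{XP} describe the local structure of a common horizon, assuming that one forms. The mergers of Hintz \cite{Hintz} start at a distance independent of the small mass and are followed up to the final state, so in these respects they go further than Theorem \ref{extreme}. They are adiabatic, and he notes that the evolution of general glued data will not be. For the formation of trapped surfaces from gravitational waves, see Christodoulou \cite{Chr} and Li \cite{Li}. Shen and Wan \cite{SW} construct data from which several black holes form, and conjecture a threshold between escape and merger for them.

\section{Equations: transformation to a cylinder}\label{secequations}

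We use Gaussian coordinates: $(t,x)$ is the point at proper time $t$ on the geodesic normal to $\Sigma$ at $x$. Then $\g=-dt^2+g_t$. When $k=0$, the Einstein equations give
\[
R(g)=0,\qquad g_t=g-t^2\Ric(g)+O(t^3).
\]
Let $f$ be a smooth function and $h$ a small parameter. The graph $t=hf(x)$ has induced metric $g+O(h^2)$ and second fundamental form $h(\nabla^2f-f\Ric)+O(h^2)$. If $S\subset\Sigma$ is minimal, then $\tr_S\nabla^2f=\Delta_Sf$ and $\tr_S\Ric=-\Ric(\nu,\nu)$. Hence the graph of $hf$ over $S$ has
\begin{equation}\label{push}
\theta_\pm=h\big(\Delta_Sf+\Ric(\nu,\nu)f\big)+O(h^2).
\end{equation}
We also recall that if a metric is multiplied by $\psi^4$, the mean curvature $H$ of a surface becomes
\begin{equation}\label{conf}
\psi^{-2}\big(H+4\,\pa_\nu\log\psi\big).
\end{equation}

For Theorem \ref{extreme} we take $p_1=0$ and write $x=\frac{m_1}{2}e^z\omega$, with $(z,\omega)\in\R\times\Sp$. The second puncture becomes $p=(\ell,\omega_0)$. Let $\sigma$ be the unit round metric and $\vartheta$ the angle between $\omega$ and $\omega_0$, and set
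\[
\bar g=dz^2+\sigma,\qquad \zeta=z-\ell,\qquad \rho=2\sin\frac\vartheta2,\qquad
D^2=2\cosh\zeta-2\cos\vartheta=4\sinh^2\frac\zeta2+\rho^2 .
\]
Then $|x-p_2|^2=d\,|x|\,D^2$. After division by the constant $4m_1^2$, the metric \eqref{BL} reads
\begin{equation}\label{cyl}
g=\Psi^4\bar g,\qquad \Psi=\cosh\frac z2+\frac{\ep}{D},\qquad \ep=\frac\mu2\,e^{-\ell/2}.
\end{equation}
By \eqref{conf}, the spheres $z=\mathrm{const}$ have
\begin{equation}\label{Hz}
H=\Psi^{-3}\Big(2\sinh\frac z2-\frac{4\ep\sinh\zeta}{D^3}\Big).
\end{equation}
They are common when $z>\ell$.

For $\ep=0$, \eqref{cyl} is the Schwarzschild slice $g_0$ with a throat of radius one at $z=0$. We write $\g_0$ for its development. At the throat the Gauss equation gives $\Ric(\nu,\nu)=-1$. By \eqref{push} and \eqref{Hz}, the spheres on which $t$ and $z$ are constant have expansions
\begin{equation}\label{theta0}
\Theta^0_\pm=-t\pm z+O(t^2+z^2)
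\end{equation}
for $\g_0$. In these coordinates we always normalize null normals $n_\pm$ by $dt(n_\pm)=1$.

\section{Definitions and auxiliary lemmas}\label{seclemmas}

\subsection{Two known results}

The first is Cauchy stability. It follows from the energy estimate for the difference of two solutions in wave gauge; see \cite{Ring}.

\begin{lemma}\label{CS}
Let $\mathcal K$ be a compact subset of the development of smooth vacuum data on a manifold $U$, and let $j\ge0$. There are $N,C,\delta_0$ and a compact set $U'\subset U$ with the following property. If other vacuum data differ from the given ones by $\delta\le\delta_0$ in $C^N(U')$, then their development contains a copy of a neighborhood of $\mathcal K$, on which the two metrics differ by at most $C\delta$ in $C^j$. The identification is the identity on $U$, and may be made by Gaussian coordinates if these cover $\mathcal K$. The constants are uniform over compact families of smooth data.
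\end{lemma}

The development of an open subset of $\Sigma$ embeds in $\cM$ as its domain of dependence. In particular, the causal past of a point, down to $\Sigma$, can be computed in any such local development that contains the point.

The second result is due to Andersson and Metzger \cite{AM}.

\begin{lemma}\label{AM}
Let $\Omega$ be a compact domain in a three-dimensional data set, with $\theta_+<0$ on its inner boundary and $\theta_+>0$ on its outer boundary. Let $\mathcal T$ be the union of all regions bounded by the inner boundary and a surface with $\theta_+\le0$. Then the outer boundary of $\mathcal T$ is a smooth, embedded, stable surface with $\theta_+=0$, and it is the outermost such surface. Its area and second fundamental form are bounded in terms of the curvature, injectivity radius and volume of $\Omega$ and the $C^1$ norm of $k$.
\end{lemma}

Here \emph{stable} means that the linearization of $\theta_+$ under normal variations has nonnegative principal eigenvalue. For $k=0$ this is the usual inequality
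\begin{equation}\label{stab}
\int_S|\nabla f|^2-\Ric(\nu,\nu)f^2\ \ge\ \int_S|A|^2f^2\qquad\text{for all }f\in C^\infty(S),
\end{equation}
where $A$ is the second fundamental form of $S$.

\subsection{Common minimal surfaces}

\begin{defi}\label{defconv}
Vacuum data $(g_n,k_n)$ on $\Sigma$ \emph{converge} to $(g_d,0)$ if they converge smoothly on compact sets and there is $r_0>0$, independent of $n$, such that
\[
\theta_+>0\ \text{ on }\{|x|=r\}\ \text{ for } r\ge1/r_0,\qquad
\theta_+<0\ \text{ on }\{|x-p_i|=r\}\ \text{ for } r\le r_0 .
\]
\end{defi}

The last condition is a weak form of uniform asymptotic flatness of the three ends. By \eqref{conf}, if $d_n\to d>0$ then $(g_{d_n},0)$ converges to $(g_d,0)$, after a dilation that matches the punctures.

\begin{lemma}\label{compact}
Suppose that $(g_n,k_n)$ converges to $(g_d,0)$ and that each $(g_n,k_n)$ contains a common surface with $\theta_+\le0$. Then the apparent horizon of each $(g_n,k_n)$ has a common component, and $g_d$ has a common stable minimal surface.
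\end{lemma}

\begin{proof}
For each $n$, apply Lemma \ref{AM} in a domain that is bounded by coordinate spheres as in Definition \ref{defconv} and contains the given surface. The region $\mathcal T_n$ contains the spheres $|x-p_i|=r_0$. By the maximum principle it lies in $|x|<1/r_0$. So its outer boundary is also the apparent horizon of a domain that does not depend on $n$.

The region inside the given surface is connected, so it lies in one component of $\mathcal T_n$. Let $S_n$ be the boundary component of that component which faces infinity. It is common and stable, and its area and curvature are bounded uniformly in $n$.

By elliptic regularity, a subsequence of the $S_n$ converges smoothly, with finite multiplicity, to a closed connected minimal surface $S$ of $g_d$. The local sheets of the limit are ordered minimal graphs, so the maximum principle shows that $S$ is embedded. A closed embedded surface in $\R^3$ is two-sided. The sheets of $S_n$ over $S$ are therefore globally ordered, and there is only one because $S_n$ is connected. Thus $S_n$ is a graph over $S$, and $S$ is common. The principal eigenvalue is continuous under this convergence, so $S$ is stable.
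\end{proof}

\begin{lemma}\label{critical}
There is an absolute constant $C$ such that $m_1/2\le d_*\le C(m_1+m_2)$. The metric $g_{d_*}$ has a common stable minimal surface.
\end{lemma}

\begin{proof}
If $\ell<0$, the sphere $z=0$ is common and has $H<0$ by \eqref{Hz}. This gives the lower bound.

Suppose that $g_d$ has a common surface with $H\le0$. By Lemma \ref{compact}, applied to a constant sequence, its outermost minimal surface has a common component $S$. The Penrose inequality of Huisken and Ilmanen \cite{HI} bounds the area of each component by $16\pi(m_1+m_2)^2$. Since $S$ encloses both punctures, it contains a point $x$ equidistant from them. On the ball $B(x,d/4)$, rescaled to unit size, $g_d$ tends smoothly to the Euclidean metric as $d/(m_1+m_2)\to\infty$. When this ratio is large, the monotonicity formula gives $|S|\ge cd^2$. The upper bound follows.

The last assertion is Lemma \ref{compact} for a sequence $d_n\to d_*$.
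\end{proof}

\begin{lemma}\label{shear}
No common minimal surface of $g_d$ is totally geodesic.
\end{lemma}

\begin{proof}
Umbilic points are conformally invariant. A totally geodesic closed surface is therefore a Euclidean sphere, say $r=r_1$, where $r=|x-x_1|$. Both punctures are inside it, so outside we can expand
\[
\psi=1+\sum_{l\ge0}r^{-l-1}Y_l,
\]
with $Y_l$ a spherical harmonic of degree $l$. By \eqref{conf}, minimality means $\pa_r\psi+\psi/(2r_1)=0$ at $r=r_1$. For $l\ge1$ this gives $(l+\frac12)Y_l=0$. Hence $\psi=1+Y_0/r$ outside the sphere, and everywhere by analyticity. This is impossible because $\psi$ has two poles.
\end{proof}

\section{Structural stability at the critical separation}\label{secstability}

\begin{proof}[Proof of Theorem \ref{main}]
Let $S$ be the surface of $g_{d_*}$ given by Lemma \ref{critical}. Let $\lambda_1$ be the first eigenvalue of $-\Delta_S-\Ric(\nu,\nu)$, with eigenfunction $f>0$. By \eqref{stab} and Lemma \ref{shear},
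\[
\lambda_1\int_Sf^2\ \ge\ \int_S|A|^2f^2>0 .
\]
The Gauss equation reads $\Ric(\nu,\nu)=-K_S-\frac12|A|^2$, where $K_S$ is the Gauss curvature. Testing \eqref{stab} with a constant gives $\int_SK_S\ge\frac12\int_S|A|^2>0$, so $S$ is a sphere.

Extend $f$ to a nonnegative function with compact support in $\Sigma$. For small $h>0$, the graph $t=hf$ is a spacelike Cauchy surface in the causal future of $\Sigma$. By \eqref{push}, the part $S_h$ of this graph over $S$ has
\[
\theta_\pm=-h\lambda_1f+O(h^2).
\]
Fix $h$ so small that $S_h$ is trapped. It is common because it is isotopic to $S$.

The region between $\Sigma$ and the graph has compact closure. Being spacelike and being trapped are open conditions on the metric. By Lemma \ref{CS} there is $d^*>d_*$ such that, for $d_*<d<d^*$, the same graph in the Gaussian coordinates of $g_d$ is a spacelike Cauchy surface and $S_h$ is trapped. This is condition 2 of Definition \ref{defmerge}. Condition 1 holds because $d>d_*$.

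Finally, let $(g_n,k_n)$ converge to one of these data sets. Condition 2 holds for large $n$, again by Lemma \ref{CS}. If condition 1 failed for infinitely many $n$, Lemma \ref{compact} would give a common minimal surface of $g_d$, contradicting $d>d_*$.
\end{proof}

The rest of the paper concerns Theorem \ref{extreme}. Lemma \ref{critical} shows that $\ell_*\ge0$. The upper bound is the following statement.

\begin{proposition}\label{gap}
There is an absolute constant $K_0$ such that $\ell_*\le K_0\,\mu\log(1/\mu)$ for all small $\mu$.
\end{proposition}

\begin{proof}
See Appendix \ref{appgap}.
\end{proof}

\section{Solving the linear equation near the small hole}\label{seclinear}

At the scale $\ep$, the metric \eqref{cyl} near $p$ is close to
\[
g_S=\Big(1+\frac1{|Y|}\Big)^4dY^2,\qquad Y\in\R^3\setminus\{0\}.
\]
This is the time-symmetric slice of the Schwarzschild spacetime $\g_S$ of mass $2$. Let $r$ be the area radius, so that the horizon is $r=4$.

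Let $t_S$ be the static time. Choose $\tau=t_S+F_0(r)$, with $F_0\le0$ for $r>4$ and $F_0=0$ for $r\ge8$, so that $\tau$ extends across the future horizon with timelike gradient. For example, one can cut off the Kerr--Schild time. Then $\g_S$ is a smooth stationary metric on $\R_\tau\times\{r\ge2\}$. Tensor norms refer to components in the Cartesian coordinates $(\tau,r\omega)$.

For $L\ge2$ we work on
\[
\cD_L=\{0\le\tau\le L,\ \ 2\le r\le10L-2\tau\}.
\]
All faces of $\cD_L$ are spacelike, and past-directed causal curves can leave it only through the bottom face $\tau=0$. The same is true for every metric uniformly close to $\g_S$.

Let $\Upsilon(\g)$ be the wave map gauge one-form of $\g$ relative to $\g_S$, and let $\delta^*_\g$ be the symmetric gradient. The reduced Einstein operator is
\[
\cP(\g)=\Ric(\g)-\delta_\g^*\Upsilon(\g).
\]
We denote by $\cL$ its linearization at $\g_S$. It is a stationary wave operator on symmetric two-tensors, with scalar principal part.

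\begin{thm}\label{linear}
For every $\eta>0$ and $j\ge0$ there are $j'$ and $C$, independent of $L$, such that every smooth symmetric two-tensor $u$ on $\cD_L$ satisfies
\[
\|u\|_{C^j(\cD_L)}\le Ce^{\eta L}\Big(\|\cL u\|_{C^{j'}(\cD_L)}+\|(u,\pa_\tau u)|_{\tau=0}\|_{C^{j'}}\Big).
\]
\end{thm}

\begin{proof}
This is deduced from \cite{HHV} in Appendix \ref{applinear}.
\end{proof}

\section{Iteration argument}\label{seciteration}

We now show that a perturbation of size $\delta$ stays small for any fixed multiple of the time $\log(1/\delta)$.

\begin{proposition}\label{long}
There is $c_0>0$ such that for every $\Lambda_1>0$ there are $N$ and $\delta_0$ with the following property. Let $\delta<\delta_0$ and $2\le L\le\Lambda_1\log(1/\delta)$. Let $(g,0)$ be smooth vacuum data on $\{c_0\le|Y|\le11L\}$ with $\|g-g_S\|_{C^N}\le\delta$. Then the development contains a causally convex copy of $\cD_L$ on which
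\[
\|\g-\g_S\|_{C^6(\cD_L)}\le\delta^{1/2}.
\]
The part $r\ge8$ of the bottom face lies on the initial slice. The causal past of the rest of that face meets the initial slice inside $\{|Y|\le1/c_0\}$.
\end{proposition}

\begin{proof}
\underline{Step 1: Change of slice.} In the Kruskal manifold, $\{\tau=0,\ r\ge2\}$ is part of a spacelike Cauchy surface that lies in the causal future of the time-symmetric slice and agrees with it outside a compact set. We apply Lemma \ref{CS} to the compact region between the two slices. This fixes $c_0$ and gives the last two assertions. It also gives vacuum data on the bottom face of $\cD_L$ within $C\delta$ of the Schwarzschild data, in as many derivatives as we wish if $N$ is large.

Choose Cauchy data for $u=\g-\g_S$ that induce these data and satisfy $\Upsilon=0$. They have size $C\delta$. It suffices to solve $\cP(\g_S+u)=0$ on $\cD_L$ with $u$ small. Indeed, the gauge condition then propagates, the solution is vacuum, and $\cD_L$ embeds in the domain of dependence of its bottom face as a causally convex set.

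\medskip
\underline{Step 2: Approximate solution.} Write $\cP(\g_S+u)=\cL u-Q(u)$. If $u$ and $u'$ are small in $C^{j+2}$, then
\begin{equation}\label{quad}
\|Q(u)-Q(u')\|_{C^j}\le C_j\big(\|u\|_{C^{j+2}}+\|u'\|_{C^{j+2}}\big)\|u-u'\|_{C^{j+2}},
\end{equation}
uniformly in $L$. Put $u_0=0$, and let $u_{n+1}$ solve $\cL u_{n+1}=Q(u_n)$ with the Cauchy data of Step 1.

We use Theorem \ref{linear} with $\eta=1/(8\Lambda_1)$, so that $e^{\eta L}\le\delta^{-1/8}$. It gives $u_1=O(\delta^{7/8})$. For $n\ge1$, the difference $u_{n+1}-u_n$ has zero Cauchy data. By \eqref{quad}, each step therefore gains a factor $\delta^{-1/8}\delta^{7/8}=\delta^{3/4}$ and loses finitely many derivatives. Consequently, for any fixed $J$, if $N$ is large and $\delta$ is small,
\[
\|u_n\|_{C^{16}}\le C_J\,\delta^{7/8},\qquad \|u_n-u_{n-1}\|_{C^{16}}\le C_J\,\delta^{3n/4},\qquad 1\le n\le J .
\]
Since $\cP(\g_S+u_J)=Q(u_{J-1})-Q(u_J)$, we obtain
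\begin{equation}\label{residual}
\|\cP(\g_S+u_J)\|_{C^{14}}\le C_J\,\delta^{3J/4}.
\end{equation}

\medskip
\underline{Step 3: The remainder.} We look for $u=u_J+w$, where $w$ has zero Cauchy data and solves the quasilinear wave equation
\[
\cP(\g_S+u_J+w)-\cP(\g_S+u_J)=-\cP(\g_S+u_J).
\]
Let $E(\tau)$ be the $H^{12}\times H^{11}$ norm of $(w,\pa_\tau w)$ on the slice of $\cD_L$ at time $\tau$. The fluxes through the lateral faces have the favorable sign. As long as $E$ and $\|u_J\|_{C^{16}}$ stay below a fixed small constant, the energy estimate and \eqref{residual} give
\[
E(\tau)\le C_J\,L^3e^{C_0\tau}\delta^{3J/4}.
\]
The rate $C_0$ depends only on $\g_S$. In particular, it is independent of $J$, $L$ and $\delta$.

We have $e^{C_0L}\le\delta^{-C_0\Lambda_1}$. Choose $J$ with $3J/4>C_0\Lambda_1+2$, then $N$, and then $\delta_0$. This gives $E\le\delta$, so by continuity the solution exists on all of $\cD_L$. Sobolev embedding yields $\|u\|_{C^6}\le C_J\delta^{7/8}+C\delta\le\delta^{1/2}$.
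\end{proof}

\section{Choosing the trapped sphere}\label{secsphere}

We return to the metric \eqref{cyl}. Fix $\Lambda\ge1$, assume that
\[
0\le\ell\le T,\qquad\text{where } T=\Lambda\,\ep\log(1/\ep),
\]
and define
\[
W=\Big\{0\le t\le4T,\ \ \tfrac32T\le z\le\tfrac52T,\ \ \omega\in\Sp\Big\},\qquad q=\sqrt{\rho^2+T^2}.
\]
On $W$ we have $T/2\le\zeta\le5T/2$, so $D$ is comparable to $q$.

Throughout this section $\ep$ is small depending on $\Lambda$, but \emph{the constants $C$ do not depend on $\Lambda$}. Note that $T^2\ll\ep\ll T$. Derivatives and norms refer to the product metric $\bar\g=-dt^2+\bar g$.

\subsection{The metric above the small hole}

\begin{lemma}\label{chart}
Gaussian coordinates embed $W$ in $\cM$, and on $W$
\begin{equation}\label{metric}
|\nabla^j(\g-\g_0)|\le C\ep\,q^{-1-j},\qquad j=0,1,2 .
\end{equation}
If $P,P'\in W$ and $P'$ is in the causal past of $P$ in $\cM$, then
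\begin{equation}\label{almost}
t(P')\le t(P)+C\ep .
\end{equation}
\end{lemma}

\begin{proof}
Let $x\in W\cap\{t=0\}$ and write $q=q(x)$. Let $C_1\ge10$ be a large absolute constant.

\medskip
\underline{The region $q\ge C_1T$.} On a ball $B(x,cq)$, formula \eqref{cyl} gives $|\nabla^j(g-g_0)|\le C_j\ep q^{-1-j}$ for all $j$. After rescaling by $q$, the metrics $g_0$ lie in a compact family, and $g-g_0=O(\ep/q)$ with all derivatives. By Lemma \ref{CS}, Gaussian coordinates exist on $[0,c'q]\times B(x,cq/2)$ and \eqref{metric} holds there. If $c'$ is small, the coordinate speed of light there is at most $2$. We fix $C_1$ so that $c'C_1\ge5$ and $cC_1\ge40$.

\medskip
\underline{The region $q\le2C_1T$.} Let $y$ be normal coordinates for $\bar g$ at $p$, and put
\[
Y=\frac y\ep,\qquad L=\frac{C_1T}{\ep}=C_1\Lambda\log(1/\ep).
\]
For $|y|\le11C_1T$ we have
\[
\bar g=dy^2+O(|y|^2),\qquad D=|y|\big(1+O(|y|^2)\big),\qquad \cosh\frac z2=1+O(T^2).
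\]
It follows that $\ep^{-2}g-g_S=O(T^2)$ on $\{c_0\le|Y|\le11L\}$, with any fixed number of derivatives in $Y$. So Proposition \ref{long} applies with $\delta=\ep$ and $\Lambda_1=C_1\Lambda$.

Consider the part of $\cD_L$ where $0\le\ep\tau\le5T$ and $T/4\le|y|\le4C_1T$, in the coordinates $(\ep\tau/T,\,y/T)$. There $T^{-2}\g$ differs from the Minkowski metric, in $C^6$, by at most
\[
C\frac\ep T+C\ep^{1/2}L^6\le C\frac\ep T .
\]
The first term is the Schwarzschild field and the second is the error in Proposition \ref{long}. In the same coordinates, the normal exponential map is then $C\ep/T$-close to the identity in $C^4$, and it is an embedding of the part of $W$ where $q\le2C_1T$. Hence, in Gaussian coordinates rescaled by $T$, the metric is Minkowskian up to $C\ep/T$ in $C^2$. The metric $\g_0$ is Minkowskian up to $CT^2$ in these coordinates. This proves \eqref{metric} in this region. It also shows that
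\begin{equation}\label{times}
|\ep\tau-t|\le C\ep .
\end{equation}

\medskip
\underline{Injectivity and causality.} Let $P=(t,x)$ and $P'=(t',x')$ be in $W$, and suppose that the image of $P'$ in $\cM$ equals that of $P$ or lies in its causal past. Then $x'\in J^-(P)\cap\Sigma$. In both regions this set lies within distance $10T$ of $x$. In the second region we use here that the speed of light is at most $2$ outside a ball $|y|\le C\ep$, together with the last assertion of Proposition \ref{long}.

If $q(x)\ge C_1T$, both points belong to one Gaussian chart, which contains the past of $P$ down to $\Sigma$. Thus $t'\le t$. If $q(x)\le C_1T$, then $q(x')\le2C_1T$ and both points lie in $\cD_L$. This set is causally convex and $\tau$ is a time function on it, so \eqref{almost} follows from \eqref{times}. In either case the two points lie in a region on which the exponential map is injective. Therefore it is injective on $W$.
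\end{proof}

Let $\Theta_\pm$ be the expansions, for $\g$, of the spheres on which $t$ and $z$ are constant.

\begin{lemma}\label{spheres}
On $W$ we have $|\Theta_\pm+t\mp z|\le CT^2+C_2\,\ep T q^{-3}$, where $C_2$ is an absolute constant.
\end{lemma}

\begin{proof}
At $t=0$ we have $\Theta_\pm=\pm H$. Since $z$ and $\zeta$ are $O(T)$ and $q\le3$, formula \eqref{Hz} gives
\[
|\Theta_\pm-\Theta^0_\pm|\le C\frac{\ep T}{q}+C\frac{\ep T}{q^3}\le C\frac{\ep T}{q^3}\qquad\text{at }t=0 .
\]
The expansions involve one derivative of the metric, so $|\pa_t(\Theta_\pm-\Theta_\pm^0)|\le C\ep q^{-3}$ by \eqref{metric}. Now integrate over $t\le4T$ and use \eqref{theta0}.
\end{proof}

\subsection{The sphere}

For $\g_0$, the sphere $t=3T$, $z=2T$ is trapped with a margin of order $T$. Near the small hole, the error in Lemma \ref{spheres} is much larger than this margin. We cancel it by moving the sphere in the time direction. Set
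\[
B=C_2+1,\qquad f(\omega)=-B\ep\log(T+q),\qquad S'=\{t=3T+f(\omega),\ z=2T\}.
\]
Assume from now on that $\Lambda\ge20B$. Since $\ep\le T+q\le3$,
\begin{equation}\label{fbounds}
|f|\le B\ep\log(1/\ep)\le\frac T{20},\qquad |\nabla f|\le\frac{C\ep}{q},\qquad|\nabla^2f|\le\frac{C\ep}{q^2}.
\end{equation}

\begin{lemma}\label{trapped}
The sphere $S'$ is trapped.
\end{lemma}

\begin{proof}
A function $G(\rho)$ on $\Sp$ has
\[
\Delta_\sigma G=\Big(1-\frac{\rho^2}4\Big)G''+\Big(1-\frac{3\rho^2}{4}\Big)\frac{G'}{\rho}.
\]
For $G=\log(T+q)$ we have $\rho G'=1-T/q$, so $G''+G'/\rho=T/q^3$. Both $\rho G'$ and $\rho^2G''$ are bounded. Therefore
\begin{equation}\label{lap}
\Delta_\sigma f=-\frac{B\ep T}{q^3}+O(\ep).
\end{equation}

Let $X(\omega)=(3T+f(\omega),2T,\omega)$, and let $\gamma$ be the metric induced by $\g$ on $S'$. Let $\Gamma$ be the difference between the connections of $\g$ and $\bar\g$. In Gaussian coordinates $\g(\pa_t,n_\pm)=-1$, so
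\[
\theta_\pm=\gamma^{ab}\nabla^2_{ab}f-\gamma^{ab}\,\g\big(\Gamma(\pa_aX,\pa_bX),n_\pm\big).
\]
At a given point, the last term is a smooth function of $\nabla f$. It equals $\Theta_\pm$ when $\nabla f=0$, and its Lipschitz constant is at most $C|\Gamma|$. Also $\gamma=\sigma+O(|\g-\bar\g|+|\nabla f|^2)$. By \eqref{metric},
\[
|\g-\bar\g|\le C\Big(T^2+\frac\ep q\Big),\qquad|\Gamma|\le C\Big(T+\frac\ep{q^2}\Big).
\]
Using \eqref{fbounds} and $q\ge T$, we find
\[
\big|\theta_\pm-\Theta_\pm-\Delta_\sigma f\big|\le C\ep+\frac{C\ep^2}{q^3}.
\]
Together with Lemma \ref{spheres} and \eqref{lap}, this gives
\[
\theta_\pm\le\Big(-T+\frac T{20}+CT^2+C\ep\Big)+\frac{\ep}{q^3}\big(-T+C\ep\big).
\]
Both terms are negative when $T$ and $\ep/T$ are small.
\end{proof}

\begin{lemma}\label{slice}
The sphere $S'$ lies in a smooth spacelike Cauchy surface to the future of $\Sigma$, and it is common.
\end{lemma}

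\begin{proof}
The function $t-f$ has timelike gradient on $W$. So
\[
V=\{t=3T+f(\omega),\ |z-2T|\le T/10\}
\]
is a compact spacelike hypersurface with boundary. We claim that it is acausal in $\cM$.

Suppose that a past-directed causal curve goes from $P\in V$ to $P'\in V$. It cannot stay in $W$, where $t-f$ strictly decreases along it. The speed of light in $W$ is at most $2$, so its first exit point $P''$ satisfies $t(P'')\le t(P)-T/5$. By \eqref{almost},
\[
t(P')\le t(P)-\frac T5+C\ep .
\]
But \eqref{fbounds} gives $t(P')\ge t(P)-T/10$. This contradiction proves the claim.

Bernal and S\'anchez \cite[Theorem 1.1]{BS} proved that a compact spacelike acausal hypersurface with boundary, in a globally hyperbolic spacetime, extends to a smooth spacelike Cauchy surface. We apply this in $I^+(\Sigma)$, whose Cauchy surfaces are also Cauchy surfaces of $\cM$.

Finally, $S'$ is isotopic along normal geodesics to the sphere $z=2T$ in $\Sigma$. That sphere is common because $2T>\ell$.
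\end{proof}

\begin{proof}[Proof of Theorem \ref{extreme}]
The bounds on $\ell_*$ are Lemma \ref{critical} and Proposition \ref{gap}. Let $\ell_*<\ell\le K\mu\log(1/\mu)$. For small $\mu$ we have $\mu/3\le\ep\le\mu/2$, and so $0\le\ell\le3K\ep\log(1/\ep)$. Take $\Lambda=\max\{3K,20B\}$. Lemmas \ref{trapped} and \ref{slice} give condition 2 of Definition \ref{defmerge}. Condition 1 holds because $\ell>\ell_*$.
\end{proof}

\appendix

\section{Proof of the linear estimate}\label{applinear}

We prove Theorem \ref{linear}. First we state what we use from \cite{HHV}.

Let $r_*=r+4\log(r-4)$. Let $t_*$ be equal to $t_S+r_*$ near the horizon and to $t_S-r_*$ for large $r$, with $t_*-\tau$ a smooth function of $r\ge2$. Then
\begin{equation}\label{tstar}
\tau-2r-C\le t_*\le\tau-r+C .
\end{equation}
Let $H_b^{s,l}$ be the space of tensors on $\{r\ge2\}$ with $s$ derivatives along $r\pa_r$ and the rotations in $r^{-l}L^2(r^2dr\,d\omega)$. Let $\widehat\cL(\lambda)=e^{i\lambda t_*}\cL e^{-i\lambda t_*}$, acting on stationary tensors.

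The Fredholm and high energy estimates \cite[Theorem 4.3]{HHV} and mode stability \cite[Proposition 9.1]{HHV} give the following. For $s\ge4$ and $\im\lambda>0$, the operator
\[
\widehat\cL(\lambda):\{v\in H_b^{s,-1}:\widehat\cL(\lambda)v\in H_b^{s,0}\}\to H_b^{s,0}
\]
is invertible. On every strip $0<\eta\le\im\lambda\le\eta'$ there are $C$ and $n=n(s)$ such that
\begin{equation}\label{resolvent}
\|\widehat\cL(\lambda)^{-1}\phi\|_{H_b^{s,-1}}\le C(1+|\lambda|)^{n}\|\phi\|_{H_b^{s,0}} .
\end{equation}
By the resolvent identity, the inverse is holomorphic in $\lambda$. We need no information near $\lambda=0$.

\medskip
\underline{Step 1: Reduction to a forcing problem.} The Taylor coefficients of $u$ at $\tau=0$ are determined by its Cauchy data and by $\cL u$. Subtracting a cut-off Taylor polynomial, we may assume that $u$ vanishes at $\tau=0$ to a high finite order. Then $\phi=\cL u$ extends by zero to $\tau<0$. Extending across the other faces, we obtain a tensor supported in
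\[
\{0\le\tau\le L+1,\ 2\le r\le10L+1\}.
\]
For any prescribed $j''$, its $C^{j''}$ norm is bounded by the norms on the right of Theorem \ref{linear}, uniformly in $L$, if $j'$ is large.

\medskip
\underline{Step 2: The estimate.} Let $\widehat\phi$ be the Fourier--Laplace transform of $\phi$ in $t_*$, and define
\[
\tilde u=\frac1{2\pi}\int_{\im\lambda=\eta}e^{-i\lambda t_*}\,\widehat\cL(\lambda)^{-1}\widehat\phi(\lambda)\,d\lambda .
\]
Then $\cL\tilde u=\phi$. By \eqref{resolvent} and Plancherel's theorem,
\begin{equation}\label{planch}
\|e^{-\eta t_*}\tilde u\|_{H^s(\R;H_b^{s,-1})}\le C\|e^{-\eta t_*}\phi\|_{H^{s+n}(\R;H_b^{s,0})}.
\end{equation}
On $\cD_L$ and on the support of $\phi$, we have $r\le11L$ and $|t_*|\le C_3L$, with $C_3$ an absolute constant. Taking $s$ large and using Sobolev embedding,
\begin{equation}\label{subexp}
\|\tilde u\|_{C^j(\cD_L)}\le CL^Ce^{2C_3\eta L}\|\phi\|_{C^{j''}} .
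\end{equation}

\medskip
\underline{Step 3: $\tilde u$ is the forward solution.} By \eqref{resolvent} the contour can be shifted upward. So $\tilde u$ does not depend on $\eta$, and \eqref{planch} holds with any $\eta'>\eta$ in place of $\eta$. By \eqref{tstar}, $\tilde u$ and its first derivatives are then $O(r^Ce^{\eta'(\tau-r)})$. Thus the energy of $\tilde u$ on the slices $\tau=\mathrm{const}$ is finite, and it decays faster than any exponential as $\tau\to-\infty$.

For $\tau\le0$ we have $\cL\tilde u=0$, so the energy grows at most at a fixed exponential rate. Hence $\tilde u=0$ for $\tau\le0$. Uniqueness for the Cauchy problem gives $\tilde u=u$ on $\cD_L$. Since $\eta>0$ is arbitrary, \eqref{subexp} proves the theorem. \hfill$\Box$

\section{Proof of the bound on the critical gap}\label{appgap}

We prove Proposition \ref{gap}. Take $\ell=\ell_*$ in \eqref{cyl}. By Lemma \ref{critical}, we have $0\le\ell\le C$, and there is a common minimal surface $S$. For small $\ep$, the mean curvature \eqref{Hz} is negative for $z\le-1$ and positive for $z\ge\ell+1$. By the maximum principle, $S\subset\{-1\le z\le\ell+1\}$. In particular $D\le C$ on $S$.

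All derivatives below refer to $\bar g$. We have
\[
\nabla^2\big(\tfrac12D^2\big)=\cosh\zeta\,dz^2+\cos\vartheta\,\sigma,\qquad
\big|\nabla\big(\tfrac12D^2\big)\big|^2=\sinh^2\zeta+\sin^2\vartheta .
\]
Hence, on $S$,
\begin{equation}\label{hess}
\nabla^2D=\frac{\bar g-dD\otimes dD}{D}+O(D),\qquad|\nabla D|^2=1+O(D^2),\qquad \pa_zD=\frac{\sinh\zeta}{D},\qquad|\zeta|\le D .
\end{equation}

Let $Z=\max_S\zeta$. It is positive because $S$ encloses $p$. Let $R$ be a large absolute constant. The constants $c$ and $C$ below do not depend on $R$. Put
\[
a=e^3R\ep,\qquad s=\max\Big\{R\ep,\frac Z2\Big\},\qquad
\varphi(D)=a\Big(\log D+\frac{s}{4D}\Big),\qquad F=\zeta+\varphi(D).
\]
For $D\ge s$ we have $0<\varphi'\le a/D$. We assume that
\begin{equation}\label{contra}
\ell\ge2a\log(1/\ep)
\end{equation}
and derive a contradiction for small $\ep$. Since $\ep\le\mu/2$, this proves the proposition with $K_0=2e^3R$.

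\medskip
\underline{Step 1: The maximum of $F$ on $S\cap\{D\ge s\}$ is attained where $D>s$.} Where $D=s$ we have $F\le s+\varphi(s)$. It suffices to find a point of $S\cap\{D\ge s\}$ with a larger value.

If $s=Z/2$, the highest point of $S$ has $D\ge\zeta=2s$. There $F\ge2s+\varphi(s)$.

Otherwise $s=R\ep$, $Z<2s$ and $a=e^3s$. Since $S$ is common, it meets the ray $\{\omega=\omega_0,\ \zeta>0\}$, at a point with $D\le2\sinh s<a$. It also meets the line $\{\omega=-\omega_0\}$, where $D\ge2>a$. Being connected, it contains a point with $D=a$. At that point
\[
F\ge-a+\varphi(a)\ge\varphi(s)+\tfrac74a>\varphi(s)+s .
\]

Let $x$ be a maximum point. Since $F(x)>\varphi(s)$, at $x$ we have
\[
\zeta>-a\log(D/s)\ge-a\log(1/\ep),
\]
provided $R$ exceeds the upper bound for $D$. By \eqref{contra},
\begin{equation}\label{zpos}
z(x)\ge a\log(1/\ep).
\end{equation}

\medskip
\underline{Step 2: The Laplacian at the maximum.} By \eqref{conf}, the mean curvature of $S$ for $\bar g$ is $-4\pa_\nu\log\Psi$. At $x$ the gradient of $F$ is normal to $S$, so
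\begin{equation}\label{maxpr}
0\ge\Delta_SF=\tr_S\nabla^2F+4\,\nabla\log\Psi\cdot\nabla F .
\end{equation}
Let $w=\pa_\nu D$. Since $\nabla^2\zeta=0$ and $D\ge s$, \eqref{hess} gives
\[
\tr_S\nabla^2F=\frac{2aw^2}{D^2}+\frac{as(1-3w^2)}{4D^3}+O(a)\ \ge\ \frac{as}{4D^3}-Ca .
\]
The other term in \eqref{maxpr} is
\[
\frac{2\sinh(z/2)}{\Psi}\big(1+\varphi'\,\pa_zD\big)-\frac{4\ep}{\Psi D^2}\Big(\frac{\sinh\zeta}{D}+\varphi'|\nabla D|^2\Big).
\]
At $x$ we have $1\le\Psi\le C$, $0<z\le C$ and $\zeta\le2s$. So this term is at least
\[
cz-\frac{Cza}{D}-\frac{C\ep(s+a)}{D^3}.
\]
Now $\ep(s+a)\le2as/R$. We fix $R$ so large that the last term is at least $-as/(8D^3)$. Then \eqref{maxpr} becomes
\begin{equation}\label{final}
0\ge\frac{as}{8D^3}+cz-\frac{Cza}{D}-Ca .
\end{equation}

\medskip
\underline{Step 3: Conclusion.} If $D\ge2Ca/c$, the right side of \eqref{final} is at least $cz/2-Ca$. By \eqref{zpos} this is positive for small $\ep$.

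If $D\le2Ca/c$, the first term in \eqref{final} is at least a positive constant, depending on $R$, times $1/\ep$. The negative terms stay bounded because $a/D\le a/s\le e^3$. So the right side is again positive for small $\ep$.

In both cases we contradict \eqref{final}. Hence \eqref{contra} is false. \hfill$\Box$

\end{document}
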